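\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\eps}{\epsilon}
\newcommand{\Fr}{F_{\mathrm{root}}}
\newcommand{\stage}[1]{\medskip\noindent\underline{\textsc{#1:}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Computing nearly minimal interpolants in $C^{1,1}(\R^d)$ and
$C^m(\R^d)$ with $N\log N$ work}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let the values of a function, and perhaps some of its derivatives, be
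prescribed at $N$ points of $\R^d$. We give a deterministic algorithm that
constructs an interpolant $F$ for which $\Lip(\nabla F)$ is within a factor
$1+\eps$ of the least possible. In every fixed dimension the one time work is
$\eps^{-C}N\log N$, the storage is $\eps^{-C}N$, and a query costs
$C\log(N/\eps)$. The same bounds hold for the $C^m$ norm, for every $m$.
\end{abstract}

\section{Introduction}

Among the functions in $C^{1,1}(\R^d)$ that fit given data on a set $E$ of $N$
points, one would like to find one that makes
\[
\Lip(\nabla F)=\sup_{x\ne y}\frac{|\nabla F(x)-\nabla F(y)|}{|x-y|}
\]
as small as possible. Herbert-Voss, Hirn and McCollum \cite{HHM} studied two
versions of this question. In the \textsc{Jet interpolation problem} both values
and gradients are prescribed on $E$, and in the \textsc{Function interpolation
problem} only values are. We solve both to any fixed relative accuracy with
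$O(N\log N)$ work.

The method applies to any order of smoothness, so fix $m,d\ge1$. Let $\PP$ be the
space of polynomials of degree at most $m$. If $F$ is $m$ times continuously
differentiable, its \emph{jet} $J_xF\in\PP$ is its Taylor polynomial at $x$. Set
\[
|F|_x=\nu_x\big((\partial^\alpha F(x))_{|\alpha|\le m}\big),\qquad
\|F\|=\sup_{x\in\R^d}|F|_x,
\]
where the family $\nu_x$ is of one of two types.
\begin{itemize}
\item[(H)] \emph{Homogeneous:} $\nu_x$ is independent of $x$ and is a norm of the
entries with $|\alpha|=m$.
\item[(I)] \emph{Inhomogeneous:} the $\nu_x$ are norms of all the entries,
uniformly equivalent to the maximum norm, and $\nu_x\le(1+C|x-y|)\nu_y$ for
$|x-y|\le1$.
\end{itemize}
We assume that $\nu_x$ can be evaluated to within a factor $1+\eps$ with
$\eps^{-C}$ work. Throughout, $C$ and $c$ denote positive constants that depend
only on $m$, $d$ and the constants in these assumptions. The operator norm of the
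Hessian is of type (H) and gives $\|F\|=\Lip(\nabla F)$. The usual norm
$\sup_x\max_{|\alpha|\le m}|\partial^\alpha F(x)|$ is of type (I).

\stage{Nearly minimal interpolation problem} The input is a number
$0<\eps\le1/2$, a set $E\subset\R^d$ of $N\ge2$ points, and for each $a\in E$ an
order $0\le k_a\le m$ and numbers $f_a^\alpha$, $|\alpha|\le k_a$. An
\emph{interpolant} is a $C^m$ function with $\partial^\alpha F(a)=f_a^\alpha$ for
all these $a$ and $\alpha$. Let $\|f\|_E$ be the infimum of $\|F\|$ over all
interpolants. Compute an interpolant with $\|F\|\le(1+\eps)\|f\|_E$.
\medskip

As in \cite{FK2,HHM}, computing $F$ means doing some \emph{one time work}, after
which a query $x\in\R^d$ is answered with $J_xF$. Our computer stores exact real
numbers. An arithmetic operation or a comparison costs one unit of work. So does
rounding down to an integer or to a power of two, which we use to handle dyadic
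cubes.

\begin{theorem}\label{thm:main}
For all $m,d\ge1$ and every norm of type \textup{(H)} or \textup{(I)}, there are
deterministic algorithms that do the following with $\eps^{-C}N$ storage.
\begin{enumerate}
\item With $CN\log N+\eps^{-C}N$ work, compute a number $M$ such that
$\|f\|_E\le M\le(1+\eps)\|f\|_E$, and the jets on $E$ of an interpolant of norm
at most $M$.
\item With $\eps^{-C}N\log N$ one time work and $C\log(N/\eps)$ query work,
compute an interpolant $F$ such that $\|F\|\le(1+\eps)\|f\|_E$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
The \textsc{Jet} and \textsc{Function interpolation problems} in $C^{1,1}(\R^d)$
can be solved within these bounds, with $\Lip(\nabla F)$ at most $1+\eps$ times
its minimum.
\end{corollary}

We compare this with earlier work. The algorithm of \cite{HHM} rests on the sharp
forms of Whitney's theorem due to Wells \cite{Wells} and Le Gruyer \cite{LG}. For
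jets it finds the minimum of $\Lip(\nabla F)$ exactly with $O(N^2)$ work, or to
within an absolute factor $C_0>14$ with $O(N\log N)$ work
\cite[Theorem 4.1]{HHM}. For function values it achieves the factor $C_0$, up to
an additive error $O(\eps)$, with $O(N^{7/2}(\log N)^{1/2}\log(N/\eps))$ work.
Building the interpolant then takes $O(N^{d+2})$ work. A cutting plane method for
noisy data appears in \cite{GHMNX}. Explicit extension formulas for jets are given
in \cite{ALM} and, for higher orders and with a constant loss, in \cite{KZ}.

For general $m$ and $d$, Fefferman and Klartag \cite{FK1,FK2} interpolate function
values with $O(N\log N)$ work, losing a large factor $C(m,d)$. The closest results
to ours are three theorems of Fefferman in which the loss is $1+\eps$. If full
jets are prescribed, $C(\eps)N\log N$ work suffices, with $C(\eps)$ exponential in
$1/\eps$ \cite{F1,F2}. If function values are prescribed, the problem reduces to a
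linear program of size $O(N)$ \cite{FLP}, which must still be solved. Finally, for
function values and $m=d=2$, he obtained $C(\eps)N\log N$ work \cite{F3}. As far
as we know, that theorem had not been extended to larger $m$ or $d$. Thus the new
features of Theorem \ref{thm:main} are these:
\begin{itemize}
\item The factor $C_0$ of \cite{HHM} becomes $1+\eps$, and the whole one time work
drops to $O(N\log N)$, for function values as well as for jets.
\item The bound of \cite{F3} holds for all $m$ and $d$.
\item The dependence on $1/\eps$ is polynomial, and nothing is assumed about the
spacing of $E$.
\item For $\Lip(\nabla F)$ the number $M$ can be computed without rounding, and in
that model the order $N\log N$ is optimal.
\end{itemize}

Several ingredients are borrowed. Discretizing a $C^m$ norm on fine nets, and
patching with cutoffs that vary slowly from scale to scale, are ideas of Fefferman
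\cite{F1,F2,FLP}; Proposition \ref{prop:sample} is a version of them suited to our
needs. Our tree combines ring separators, as in \cite{HM}, with an analogue of
Arora's portals \cite{Arora}. The solver uses barycentric spanners \cite{AK} and
Blackwell's approachability argument \cite{Bl}. Its recursion resembles a
multigrid W-cycle, or Peng's algorithm for maximum flow \cite{Peng}. Linear
programs of small treewidth can also be solved in nearly linear time by interior
point methods \cite{DLY}, but with extra logarithmic factors, some of which depend
on the conditioning.

Section \ref{sec:back} collects background and Section \ref{sec:over} outlines the
algorithm. Section \ref{sec:disc} discretizes the norm. The one time work occupies
Sections \ref{sec:tree} and \ref{sec:solve}, and Section \ref{sec:query} treats
queries and proves Theorem \ref{thm:main}. Section \ref{sec:lower} contains the
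lower bound. Appendix \ref{app} supplies the convex optimization that we need.

\section{Background}\label{sec:back}

We may assume that $1/\eps$ is a power of two and exceeds a large constant. It is
enough to obtain the factor $1+C\eps$ in place of $1+\eps$.

\subsection{Norms and partitions of unity}

With $\eps^{-C}$ work we can list a set $\Xi_x$ of linear functionals of the jet at
$x$ such that
\begin{equation}\label{eq:Xi}
\max_{\xi\in\Xi_x}|\xi(F)|\le|F|_x\le(1+C\eps)\max_{\xi\in\Xi_x}|\xi(F)|.
\end{equation}
Indeed, $\nu_x$ is a norm on a space of bounded dimension. Take an $\eps$-net of
directions in the dual space. Divide each by an upper estimate of its dual norm,
accurate to a factor $1+C\eps$, obtained by testing on an $\eps$-net of vectors.

If $\sum_i\theta_i=1$ near a point, then at that point, for any smooth enough $G$,
\begin{equation}\label{eq:leibniz}
\partial^\alpha\sum_i\theta_iF_i=\sum_i\theta_i\,\partial^\alpha F_i+
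\sum_i\sum_{\beta<\alpha}\binom{\alpha}{\beta}\,
\partial^{\alpha-\beta}\theta_i\;\partial^\beta(F_i-G).
\end{equation}
Here $\beta<\alpha$ means $\beta\le\alpha$ and $\beta\ne\alpha$. When
$\theta_i\ge0$ the first sum is a convex combination, so only the second can
increase the norm. All our bump functions are piecewise polynomial and of class
$C^{m+1}$.

\subsection{Computational geometry}

Order statistics can be found with linear work \cite{BFPRT}. We also use the
following results, in which $B(x,r)$ is a closed ball.

\begin{theorem}[\cite{CK,AMNSW,AM}]\label{thm:geom}
Let $Z\subset\R^d$ be an ordered set of $n$ points. After $Cn\log(2n)$ work, and
with $Cn$ storage, one has the following.
\begin{enumerate}
\item A list of at most $Cn$ pairs $(a',b')$ of distinct points of $Z$, such that
for all $a\ne b$ in $Z$ some listed pair has $|a-a'|+|b-b'|\le|a-b|/2$.
\item A procedure that, given $x$, returns with $C\log(2n)$ work a point of $Z$
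whose distance $\tilde\rho(x)$ from $x$ is at most twice
$\rho(x)=\mathrm{dist}(x,Z)$.
\item A procedure that, given a ball $B(x,r)$ meeting $Z$, returns with
$C\log(2n)$ work the first point of some set $Z'$ with
$Z\cap B(x,r)\subset Z'\subset Z\cap B(x,2r)$.
\end{enumerate}
\end{theorem}

These are, respectively, the well separated pairs decomposition, approximate
nearest neighbor search, and approximate range search in the semigroup of indices
under $\min$.

\section{Overview of the algorithm}\label{sec:over}

\stage{One time work, part I} Cut the data into two slightly overlapping pieces
along the boundary of a box. Add to both pieces a common grid, with an unknown
value at each grid point. Interpolants of the two pieces that agree on the grid can
be patched at almost no cost in norm. For a piece of size $n$, the grid size is a
small positive power of $n$ and the relative loss is a small negative power of $n$.
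We repeat until the pieces have size $\eps^{-C}$, so the losses along a branch add
up to $C\eps$. Discretizing the norm on each final piece leaves an $\ell^\infty$
minimization problem organized along a tree.

\stage{One time work, part II} Solve that problem with linear work. Group the
pieces into blocks, and replace each block by a few linear inequalities in the
variables that it shares with other blocks. Solve the smaller problem recursively,
update the inequalities, repeat, and average the solutions. The number of
repetitions does not depend on the number of blocks, and it is much smaller than
the factor by which the problem has shrunk.

\stage{Query work} The patched function is cheap to evaluate on average over a list
of points chosen in advance. We evaluate it on such a list, and rebuild from the
samples a function that is cheap to evaluate everywhere.

\section{Discretizing the norm}\label{sec:disc}

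Given a finite set $Z$ and a finite list of points $Y$, a \emph{sample} is a vector
$w=((P_a)_{a\in Z},(w_y)_{y\in Y})\in\PP^Z\times\R^Y$. The sample $w(F)$ of a $C^m$
function has $P_a=J_aF$ and $w_y=F(y)$. In case (H) we also allow
$F\in C^{m-1,1}(\R^d)$ in this section. Then $\|F\|$ is an essential supremum and
$P_a$ is the Taylor polynomial of degree $m-1$.

\begin{proposition}\label{prop:sample}
Let $Z\subset\R^d$ have $n\ge1$ points. With $\eps^{-C}n\log(2n)$ work and
$\eps^{-C}n$ storage, one can compute a list $Y$ of at most $\eps^{-C}n$ points and
a linear map $R$ from samples to $C^{m+1}$ functions such that:
\begin{enumerate}
\item $J_a(Rw)=P_a$ for all $a\in Z$.
\item Given $x$ and a stored $w$, computing $J_x(Rw)$ takes
$C\log(2n)+\eps^{-C}$ work.
\item $\|Rw(F)\|\le(1+C\eps)\|F\|$ for all $F$.
\item With $(n/\eps)^C$ further work one can compute a matrix $A$ such that, for
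all $w$ and $F$,
\[
\|Rw\|\le(1+C\eps)\|Aw\|_\infty,\qquad \|Aw(F)\|_\infty\le(1+C\eps)\|F\|.
\]
\end{enumerate}
\end{proposition}

We start from Whitney's extension of the polynomials $P_a$ and correct it on
finitely many cubes. The correction has full strength where $Z$ does not look like
a single point, and fades out over $1/\eps$ layers of cubes.

\subsection{The cubes}

Let $\Lambda=10d$. A closed dyadic cube $Q$, with center $x_Q$ and side $r_Q$, is
\emph{inner} if
\[
\Lambda r_Q\le\tilde\rho(x_Q)\le9\Lambda r_Q
\]
and, in case (I), also $r_Q\le1$. In case (I) only, $Q$ is \emph{outer} if $r_Q=1$
and $\tilde\rho(x_Q)>9\Lambda$. In this section ``cube $Q$'' means an inner or an
outer cube.

These cubes cover $\R^d\setminus Z$. Indeed, a dyadic cube of side $r$ containing
$x$, with $2\Lambda r\le\rho(x)<4\Lambda r$, is inner unless we are in case (I) and
$r\ge2$. In that event a unit dyadic cube containing $x$ is inner or outer.

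On the concentric dilate $3Q$, the side $r_Q$ is comparable to $\rho$ in case (H)
and to $\min(\rho,1)$ in case (I). Call $Q$ and $Q'$ \emph{adjacent} if
$2Q\cap2Q'\ne\emptyset$. Adjacent cubes have comparable sides, so each cube is
adjacent to at most $C$ others. With $C\log(2n)$ work we can list the cubes
adjacent to a given one, or the cubes with $x\in2Q$ for a given $x$. Normalizing
bump functions gives a partition of unity $\theta_Q\ge0$ on $\R^d\setminus Z$, with
$\theta_Q$ supported in $2Q$ and $|\partial^\alpha\theta_Q|\le Cr_Q^{-|\alpha|}$
for $|\alpha|\le m+1$.

For inner $Q$, let $a_Q$ be the point returned by Theorem \ref{thm:geom}(3) for
$B(x_Q,10\Lambda r_Q)$, and put $P_Q=P_{a_Q}$. For outer $Q$ put $P_Q=0$. Choose a
constant $C_1$ such that $B(x_{Q'},20\Lambda r_{Q'})\subset B(x_Q,C_1r_Q)$ whenever
$Q$ and $Q'$ are equal or adjacent. The \emph{core} consists of the inner cubes $Q$
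for which some pair from Theorem \ref{thm:geom}(1) satisfies
\[
|x_Q-a'|\le2C_1r_Q,\qquad r_Q/2\le|a'-b'|\le3C_1r_Q,
\]
together with, in case (I), all inner cubes with $r_Q\ge\eps$. Let
$\Delta_Q\in[0,\infty]$ be the distance from $Q$ to the core in the adjacency
graph. Put $\lambda_Q=\max(0,1-\eps\Delta_Q)$, and call $Q$ \emph{active} if
$\lambda_Q>0$.

\begin{lemma}\label{lem:core}
Two adjacent cubes outside the core are either both outer, or both inner with the
same point $a_Q$. There are at most $\eps^{-C}n$ active cubes, and they can be
listed, together with the $\lambda_Q$, with $\eps^{-C}n\log(2n)$ work.
\end{lemma}

\begin{proof}
Let $Q$ be inner and outside the core. In case (I) we have $r_Q<\eps$, so $Q$ is
not adjacent to an outer cube. The set $K_Q=Z\cap B(x_Q,C_1r_Q)$ has diameter at
most $r_Q$, since otherwise Theorem \ref{thm:geom}(1) would put $Q$ in the core. It
contains a point within $9\Lambda r_Q$ of $x_Q$. Hence
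$K_Q\subset B(x_Q,10\Lambda r_Q)$, and $a_Q$ is the first point of $K_Q$. If $Q'$
is another such cube, adjacent to $Q$, the choice of $C_1$ gives
$K_{Q'}\subset K_Q$ and $K_Q\subset K_{Q'}$. So $a_Q=a_{Q'}$.

The core is found among $Cn\log(1/\eps)$ candidates: $C$ for each listed pair and,
in case (I), $C$ for each point of $Z$ and each dyadic scale in $[\eps,1]$. Any
other active cube $Q$ is the end of a path of fewer than $1/\eps$ cubes outside the
core, whose first cube $Q_1$ is adjacent to the core. If $Q_1$ is outer, then $Q$
is a unit cube within $C/\eps$ of $Q_1$. If $Q_1$ is inner, then $a_Q=a_{Q_1}$, so
$Q$ lies within $Cr_Q$ of that point; also $|\log(r_Q/r_{Q_1})|\le C/\eps$. Either
way, each $Q_1$ accounts for at most $C\eps^{-d}$ cubes. A breadth first search,
with the cubes kept in a balanced search tree, lists them all.
\end{proof}

\subsection{The operator}

Fix a bump $\phi\ge0$ of integral one supported in $[-1,1]^d$, and let
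$\phi_h=h^{-d}\phi(\cdot/h)$. When $Q$ is understood, write
\[
r=r_Q,\qquad h=\eps r,\qquad\sigma=\eps^{m+2}r.
\]
For active $Q$ let $Y_Q=\sigma\Z^d\cap3Q$, and let $Y$ be the concatenation of
these lists. Define
\[
\Psi_Q(x)=\sigma^d\sum_{y\in Y_Q}\big(w_y-P_Q(y)\big)\phi_h(x-y),\qquad
F_Q=P_Q+\lambda_Q\Psi_Q,
\]
and let $F_Q=P_Q$ if $Q$ is not active. Finally set $Rw=\sum_Q\theta_QF_Q$ off $Z$,
and $Rw(a)=P_a(a)$ for $a\in Z$.

\begin{proof}[Proof of Proposition \ref{prop:sample}]
All cubes close enough to $a\in Z$ are inner and inactive, with $a_Q=a$. So
$Rw=P_a$ near $a$. This proves smoothness and part 1. Part 2 follows from the
formula for $Rw$ and Lemma \ref{lem:core}.

For the other parts, note first that
\begin{equation}\label{eq:PQ}
|P_Q|_x\le(1+C\eps)\max_{a\in Z}|P_a|_a
\qquad\text{if $Q$ is outside the core and $x\in2Q$.}
\end{equation}
In case (H) this holds because the derivatives of $P_Q$ of order $m$ are constant.
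In case (I) it holds because either $P_Q=0$ or $|x-a_Q|\le C\eps$.

\emph{Part 3.} Let $\|F\|\le1$, $w=w(F)$ and $G_Q=F-P_Q$. By Taylor's theorem, or
directly if $Q$ is outer,
\begin{equation}\label{eq:GQ}
|\partial^\alpha G_Q|\le Cr^{m-|\alpha|}\quad\text{on }3Q,\qquad|\alpha|\le m.
\end{equation}
Let $Q$ be active and $x\in2Q$. The function
$y\mapsto G_Q(y)\partial^\alpha\phi_h(x-y)$ is supported in
$x+[-h,h]^d\subset3Q$ and has Lipschitz constant at most $Cr^mh^{-d-|\alpha|-1}$.
Comparing its integral with its Riemann sum gives
\begin{equation}\label{eq:riemann}
|\partial^\alpha(\Psi_Q-G_Q*\phi_h)(x)|\le C\sigma r^mh^{-|\alpha|-1}
\le C\eps r^{m-|\alpha|},\qquad|\alpha|\le m.
\end{equation}
Now
\[
P_Q+\lambda_Q\,G_Q*\phi_h=\lambda_Q\,F*\phi_h+(1-\lambda_Q)P_Q
+\lambda_Q(P_Q-P_Q*\phi_h).
\]
By convexity, $|F*\phi_h|_x\le1+C\eps$. The derivatives of order $m$ of the last
term vanish. In case (I) its other derivatives are at most $Ch\le C\eps$, because
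$r\le1$ and the derivatives of $P_Q$ are bounded on $3Q$. The middle term is absent
on the core and is otherwise controlled by \eqref{eq:PQ}. Hence
\begin{equation}\label{eq:FQ}
|F_Q|_x\le1+C\eps,\qquad x\in2Q.
\end{equation}
For inactive $Q$ this is just \eqref{eq:PQ}.

Next let $|\beta|<m$. By \eqref{eq:GQ} we have
$|\partial^\beta(G_Q*\phi_h-G_Q)|\le C\eps r^{m-|\beta|}$ on $2Q$. With
\eqref{eq:riemann} this gives, for every cube $Q$,
\[
\big|\partial^\beta\big(F_Q-F+(1-\lambda_Q)G_Q\big)\big|\le C\eps r^{m-|\beta|}
\quad\text{on }2Q.
\]
Let $Q'$ be adjacent to $Q$. If one of the two is in the core, then $1-\lambda_Q$
and $1-\lambda_{Q'}$ are at most $\eps$. Otherwise $G_Q=G_{Q'}$ by Lemma
\ref{lem:core}, and $|\lambda_Q-\lambda_{Q'}|\le\eps$. In both cases
\[
|\partial^\beta(F_Q-F_{Q'})|\le C\eps r^{m-|\beta|}\quad\text{on }2Q\cap2Q'.
\]
At a point of $2Q$, apply \eqref{eq:leibniz} with $G=F_Q$. The second sum is at
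most $C\eps r^{m-|\alpha|}$, which is at most $C\eps$ for every $\alpha$ that
enters the norm. Together with \eqref{eq:FQ}, this proves part 3.

\emph{Part 4.} The rows of $A$ are the following linear functionals of $w$:
\begin{itemize}
\item[(a)] $\xi(P_a)$, for $a\in Z$ and $\xi\in\Xi_a$;
\item[(b)] $\xi(Rw)$, for $y\in Y$ and $\xi\in\Xi_y$;
\item[(c)] $c\,r_Q^{-m}(w_y-P_Q(y))$, for $Q$ active and $y\in Y_Q$;
\item[(d)] $c\,r_Q^{|\alpha|-m}\partial^\alpha(P_Q-P_{Q'})(x_Q)$, for $Q$ active,
$Q'$ adjacent to $Q$, and $|\alpha|\le m$.
\end{itemize}
If $c$ is small, then $\|Aw(F)\|_\infty\le(1+C\eps)\|F\|$ by \eqref{eq:Xi}, part 3
and \eqref{eq:GQ}. For (d) we use that the polynomial $P_Q-P_{Q'}$ equals
$G_{Q'}-G_Q$.

Conversely, suppose $\|Aw\|_\infty\le1$, and let $Q$ be active. The rows (c) give
\begin{equation}\label{eq:Psi}
|\partial^\alpha\Psi_Q|\le Cr^mh^{-|\alpha|}\quad\text{on }\R^d,\qquad
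|\alpha|\le m+1.
\end{equation}
Using this for $Q$ and its active neighbors, and using (d), we get
$|\partial^\alpha(Rw-P_Q)|\le C\eps^{-m-1}r^{m-|\alpha|}$ on $2Q$ for
$|\alpha|\le m+1$. Every $x\in2Q$ is within $C\sigma$ of some $y\in Y_Q\cap2Q$. For
$|\alpha|\le m$, the function $\partial^\alpha(Rw-P_Q)$ therefore changes by at most
$C\eps r^{m-|\alpha|}$ between $x$ and $y$. The derivatives of $P_Q$ that enter the
norm are constant in case (H), and change by at most $C\sigma\le C\eps$ in case (I),
by (a). So the rows (b) give $|Rw|_x\le1+C\eps$.

If $x\notin Z$ lies in $2Q$ for no active $Q$, then by Lemma \ref{lem:core} the
function $Rw$ equals a single $P_Q$ near $x$, and we use \eqref{eq:PQ} and (a). If
$x\in Z$, we use (a) alone.
\end{proof}

\section{One time work, part I}\label{sec:tree}

\subsection{One cut}

\begin{lemma}\label{lem:cut}
Let $X_1\subset\R^d$ be a finite set with at least two points, let $X_2,X_3$ be
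finite lists of points, and let $\delta\le1/2$ be a power of two. With
$C(\sum_i\#X_i+\delta^{-(m+1)d})$ work one can find sets $U',U''$ with union
$\R^d$, a function $\theta$, and a set $\Sigma$ of at most $C\delta^{-(m+1)d}$
points such that:
\begin{enumerate}
\item Each of $U'$, $U''$ contains at most $(1-\frac1{4d})\#X_1$ points of $X_1$.
\item $U'\cap U''$ contains at most $3\delta\,\#X_i$ points of $X_i$, for
$i=1,2,3$.
\item $J_x\theta=0$ for $x\notin U'$, and $J_x(1-\theta)=0$ for $x\notin U''$.
Testing membership in $U'$ and $U''$, and computing $J_x\theta$, take $C$ work.
\item If two $C^m$ functions $F'$ and $F''$ take the same values on $\Sigma$, then
\[
\|\theta F'+(1-\theta)F''\|\le(1+C\delta)\max(\|F'\|,\|F''\|).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=\lceil\#X_1/(4d)\rceil$. In each coordinate take the interval from the $k$th
smallest to the $k$th largest value on $X_1$. The product of these intervals is a
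box containing more than half of $X_1$, so its longest side has length $\ell>0$.
Bisect that side, and let $B$ be a closed half of the box containing at least a
quarter of $X_1$. Write $\omega(x)$ for the distance from $x$ to $B$ in the maximum
norm. At least $k$ points of $X_1$ have $\omega\ge\ell/2$.

Give each point of each $X_i$ the weight $1/\#X_i$. Starting from the interval
$(0,\ell/2)$, bisect $\log_2(1/\delta)$ times, each time keeping the open half whose
preimage under $\omega$ has less weight. After $j$ steps at most
$3\cdot2^{-j}\#X_i$ points of $X_i$ remain, so the scans take linear work in total.
We end with an interval $(s,s+\tau)$, where $\tau=\delta\ell/2$. The sets
\[
U'=\{\omega<s+\tau\},\qquad U''=\{\omega>s\}
\]
satisfy parts 1 and 2. A product of cutoffs in one variable gives a function
$0\le\theta\le1$ that satisfies part 3 and
$|\partial^\alpha\theta|\le C\tau^{-|\alpha|}$.

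Enclose $U'$ in a cube of side $2\ell$, and let $\Sigma$ be the grid of spacing
$h=\delta^m\tau$ in this cube. For part 4, suppose $\|F'\|,\|F''\|\le1$ and put
$G=F'-F''$. Each $x\in U'$ is within $Ch$ of an $m\times\dots\times m$ block of
grid points, on which $G$ vanishes. The Taylor polynomial of $G$ of degree $m-1$ at
$x$ is therefore at most $Ch^m$ on the block. Such a polynomial is determined by its
values on the block, so rescaling gives
\[
|\partial^\beta G(x)|\le Ch^{m-|\beta|},\qquad|\beta|<m.
\]
Apply \eqref{eq:leibniz}, subtracting $F''$. The second sum vanishes off $U'$, and
on $U'$ it is at most $C\delta^m\tau^{m-|\alpha|}$ for $1\le|\alpha|\le m$. This is
at most $C\delta$ if $|\alpha|=m$ or $\tau\le1/\delta$. Only case (I) with
$\tau>1/\delta$ remains. There the derivatives of $G$ are bounded, so the second
sum is at most $C/\tau\le C\delta$.
\end{proof}

\subsection{The tree}

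Let $p\ge2$ be an integer. It is an absolute constant, chosen in Section
\ref{sec:solve}. Put
\[
\gamma=\frac1{2p(m+1)d},\qquad s_0=\eps^{-1/\gamma}.
\]
Let $Y$ be any list of points at which we shall later evaluate the interpolant; it
may be empty.

Each node $v$ of the tree carries a set $Z_v$, partitioned into \emph{data points}
$E_v\subset E$ and \emph{free points} $S_v$. It also carries a sublist $Y_v$ of
$Y$. The \emph{size} of $v$ is
\[
n_v=\#E_v+(\#S_v)^p.
\]
The exponent $p$ is what keeps the number of free points small. At the root,
$Z_v=E_v=E$ and $Y_v=Y$. A node is a leaf if $n_v\le s_0$.

If $n_v>s_0$, let $\delta_v$ be the power of two with
$n_v^{-\gamma}/2<\delta_v\le n_v^{-\gamma}$. Apply Lemma \ref{lem:cut} with
$\delta=\delta_v$. Take $X_1$ to be whichever of $E_v$ and $S_v$ contributes more to
$n_v$, take $X_2$ to be the other, and take $X_3=Y_v$. This gives $U'$, $U''$,
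$\theta_v$ and $\Sigma_v$. The child $v'$ has
\[
Z_{v'}=(Z_v\cap U')\cup\Sigma_v,\qquad E_{v'}=Z_{v'}\cap E_v,\qquad
Y_{v'}=Y_v\cap U'.
\]
The child $v''$ is defined in the same way from $U''$. An \emph{antichain} is a set
of nodes none of which is a proper ancestor of another.

\begin{lemma}\label{lem:tree}
The tree has the following properties.
\begin{enumerate}
\item Its depth is at most $C\log N$, and $\sum\delta_v\le C\eps$ along every path
from the root.
\item Over any antichain in the subtree of a node $o$, we have $\sum n_v\le Cn_o$
and $\sum\#Y_v\le C\#Y_o$.
\item For $s\ge s_0$, at most $Cn_o/s$ nodes in the subtree of $o$ have size greater
than $s$.
\item It can be built with $C(N+\#Y)\log N$ work and $C(N+\#Y)$ storage.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be an internal node and $n=n_v$. Since $\#\Sigma_v\le Cn^{1/(2p)}$ and
$\#S_v\le n^{1/p}$, adding the grid increases the size of a child by at most
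$Cn^{1-1/(2p)}\le C\delta_vn$. That is,
\[
n_{v'}\le\#(E_v\cap U')+\big(\#(S_v\cap U')\big)^p+C\delta_vn,
\]
and likewise for $v''$. By Lemma \ref{lem:cut}(1), the first two terms add up to at
most $n-n/(8d)$. Also $\delta_v\le\eps$ is small. Using Lemma \ref{lem:cut}(2) and
$x^p+y^p\le(x+y)^p$ for the sum, we obtain
\begin{equation}\label{eq:sizes}
\max(n_{v'},n_{v''})\le\kappa n_v,\qquad n_{v'}+n_{v''}\le(1+C\delta_v)n_v,
\qquad\kappa=1-\tfrac1{16d}.
\end{equation}
Similarly $\#Y_{v'}+\#Y_{v''}\le(1+3\delta_v)\#Y_v$.

Sizes decrease geometrically along a path, and $s_0^{-\gamma}=\eps$; this gives
part 1. For part 2, divide $n_v$ by the product of the factors $1+C\delta_u$ from
\eqref{eq:sizes} over the proper ancestors $u$ of $v$. This product is bounded by
part 1, and the quotient at a node is at least the sum of the quotients at its
children. The same argument applies to $\#Y_v$. For part 3, the nodes with size in
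$(s\kappa^{-i},s\kappa^{-i-1}]$ form an antichain, so there are at most
$C\kappa^in_o/s$ of them. Now sum over $i\ge0$.

Keep each $Z_v$ in lexicographic order, so that unions are merges. Then splitting
$v$ takes $C(n_v+\#Y_v)$ work, and parts 1 and 2 bound the total. We discard $E_v$
and $Y_v$ once $v$ has been split. The unsplit nodes always form an antichain. The
lists $S_v$ kept at internal nodes have total length at most
$\sum n_v^{1/p}\le CN$, by part 3. This gives the storage bound.
\end{proof}

\subsection{The minimization problem}

We introduce three kinds of variables. The first is a single variable $t$ that
multiplies the data. Second, each internal node $v$ creates one variable for each
point of $\Sigma_v\setminus Z_v$. A point keeps its variable when it passes from a
node to a child. Thus every free point of every node has a variable, and the vector
\[
u_v=\big(t,\ \text{the variables of the points of }S_v\big)
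\]
has at most $1+n_v^{1/p}$ entries.

Third, apply Proposition \ref{prop:sample} to $Z_v$ at each leaf $v$, obtaining
$R_v$ and $A_v$. This takes $\eps^{-C}N$ work in all. In the sample $w_v$ at the
leaf, set $\partial^\alpha P_a(a)=tf_a^\alpha$ for $a\in E_v$ and $|\alpha|\le k_a$.
For $a\in S_v$, set $P_a(a)$ equal to the variable of $a$. All remaining coordinates
of $w_v$ are variables created by the leaf.

An \emph{assignment} gives values to all the variables, with $t=1$. Its \emph{cost}
is
\begin{equation}\label{eq:cost}
\max_{v\text{ a leaf}}\|A_vw_v\|_\infty.
\end{equation}
Given an assignment, put $F_v=R_vw_v$ at the leaves, and
$F_v=\theta_vF_{v'}+(1-\theta_v)F_{v''}$ at the internal nodes.

\begin{proposition}\label{prop:reduce}
The least cost is at most $(1+C\eps)\|f\|_E$. If an assignment has cost $\mu$, then
$\Fr$ is an interpolant and $\|\Fr\|\le(1+C\eps)\mu$.
\end{proposition}

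\begin{proof}
For the first claim, read the values of all variables off an arbitrary interpolant
and use Proposition \ref{prop:sample}(4).

For the second, we show by induction that $F_v$ matches the data on $E_v$ and takes
the assigned values on $S_v$. At a leaf this is Proposition \ref{prop:sample}(1).
Let $v$ be internal and $a\in Z_v$. If $a$ lies in only one of $U'$ and $U''$, then
$J_aF_v$ is the jet of the corresponding child, which contains $a$. If $a$ lies in
both, then $F_{v'}-F_{v''}$ vanishes at $a$ to the prescribed order, and so does
$F_v-F_{v''}=\theta_v(F_{v'}-F_{v''})$. This completes the induction.

Each point of $\Sigma_v$ is either a data point of both children, or a free point of
both with the same variable. Hence $F_{v'}=F_{v''}$ on $\Sigma_v$. By Lemma
\ref{lem:cut}(4), the norm grows by a factor of at most $1+C\delta_v$ at $v$. At the
leaves it is at most $(1+C\eps)\mu$, and Lemma \ref{lem:tree}(1) finishes the proof.
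\end{proof}

\section{One time work, part II}\label{sec:solve}

\begin{theorem}\label{thm:solve}
For a suitable absolute constant $p$, an assignment whose cost is at most $1+C\eps$
times the least cost can be computed from the tree with $\eps^{-C}N$ work and
storage.
\end{theorem}

We define a sequence of coarser and coarser problems, reduce each to a small number
of instances of the next, and then count the work.

\subsection{The levels}

Let $b\ge1$ be an integer, also an absolute constant, to be fixed after Lemma
\ref{lem:step}. Write $s_0=2^{\ell_0}$, and put
\[
\ell_{j+1}=\Big\lfloor\Big(1+\frac1{8b}\Big)\ell_j\Big\rfloor,\qquad
s_j=2^{\ell_j},\qquad D_j=1+\lfloor s_j^{1/p}\rfloor.
\]
Let $\FF_j$ be the set of nodes of size at most $s_j$ whose parent, if there is one,
has size greater than $s_j$. Every path from the root to a leaf meets $\FF_j$ exactly
once, and $\FF_0$ is the set of leaves. For $v\in\FF_j$ the vector $u_v$ has at most
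$D_j$ entries. Let $L\ge1$ be the least index with $s_L\ge N$, so that $\FF_L$
consists of the root.

The \emph{problem of level $0$} is to minimize \eqref{eq:cost}. For $j\ge1$, a
\emph{problem of level $j$} is given by a matrix $B_v$ with at most $D_j+1$ rows for
each $v\in\FF_j$. It asks us to minimize
\[
\max_{v\in\FF_j}\|B_vu_v\|_\infty
\]
over the variables occurring in these $u_v$, subject to $t=1$. A problem of level
$L$ has nothing to choose, and so is solved exactly.

Consider a problem of level $j<L$. For $o\in\FF_{j+1}$, stack the matrices of the
nodes of $\FF_j$ in the subtree of $o$. This gives the \emph{block} $H_o$. It acts on
a pair $(u_o,z_o)$, where $z_o$ consists of variables created in the subtree of $o$.
The variables $z_o$ occur in no other block. So if we define the seminorm
\[
q_o(u)=\min_z\|H_o(u,z)\|_\infty,
\]
then the optimal value of the problem is
\begin{equation}\label{eq:opt}
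\mu^*=\min\ \max_{o\in\FF_{j+1}}q_o(u_o),
\end{equation}
where the minimum is over the variables of level $j+1$, with $t=1$.

\subsection{From one level to the next}

\begin{lemma}\label{lem:step}
Let $D=D_{j+1}$, $\eta=1/D$ and $T=144D^4$. Suppose that problems of level $j+1$ can
be solved to within a factor $\Theta$. Then a problem of level $j$ can be solved to
within a factor $(1+\eta)(1+2\eta)\Theta$, by solving $T$ problems of level $j+1$.
If each block has at most $K$ rows and columns, where $K\ge D$, the additional work
is $K^{O(1)}$ per block, with an absolute exponent.
\end{lemma}

\begin{proof}
For each block, Lemma \ref{lem:quot}(3) gives a linear surjection $\pi_o$ onto a
coordinate space of dimension at most $D$, with
$\|\pi_ou\|_\infty\le q_o(u)\le4\|\pi_ou\|_1$. In terms of the Euclidean norm,
\begin{equation}\label{eq:round}
|\pi_ou|\le\sqrt D\,q_o(u),\qquad q_o(u)\le4\sqrt D\,|\pi_ou|.
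\end{equation}
Each block keeps a vector $e_o$ in the range of $\pi_o$, initially zero. For
$i=1,\dots,T$ we do the following.
\begin{enumerate}
\item For each $o$ with $e_o\ne0$, let $\xi_o(u)=\langle e_o,\pi_ou\rangle$. Use Lemma
\ref{lem:quot}(2) to find $g_o^i$ with
\[
q_o(g_o^i)\le1,\qquad|\xi_o(u)|\le(1+\eta)\,\xi_o(g_o^i)\,q_o(u)
\quad\text{for all }u.
\]
Let $B_o$ consist of the rows of $\pi_o$ and the one further row
$\xi_o/((1+\eta)\xi_o(g_o^i))$. If $e_o=0$, let $g_o^i=0$ and $B_o=\pi_o$.
\item Solve the problem of level $j+1$ given by the matrices $B_o$. Call the solution
$u^i$, and let $\mu_i=\max_o\|B_ou_o^i\|_\infty$.
\item For each $o$, add $\pi_o\big(u_o^i-(1+\eta)\mu_ig_o^i\big)$ to $e_o$.
\end{enumerate}

We always have $\|B_ou\|_\infty\le q_o(u)$. So \eqref{eq:opt} gives
$\mu_i\le\Theta\mu^*$. By the last row of $B_o$, the vector added in step 3 has
nonpositive inner product with $e_o$. By the other rows and \eqref{eq:round}, its
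length is at most $3\sqrt D\,\mu_i$. Therefore $|e_o|^2$ increases by at most
$9D(\Theta\mu^*)^2$ in each round, and at the end
\[
|e_o|\le3\sqrt{DT}\,\Theta\mu^*.
\]

Let $\bar u$ be the average of $u^1,\dots,u^T$. It has $t=1$, and for every $o$,
\[
\pi_o\Big(\bar u_o-\frac{1+\eta}T\sum_i\mu_ig_o^i\Big)=\frac{e_o}T.
\]
The triangle inequality and \eqref{eq:round} now give
\[
q_o(\bar u_o)\le\Big(1+\eta+\frac{12D}{\sqrt T}\Big)\Theta\mu^*
=(1+2\eta)\Theta\mu^*.
\]
Finally, Lemma \ref{lem:quot}(1) supplies each $z_o$, with a further loss of
$1+\eta$. Each block has made at most $T+2$ uses of Lemma \ref{lem:quot}, and
$T\le144K^4$. This proves the bound on the work.
\end{proof}

Fix $b$ so that the additional work in Lemma \ref{lem:step} is at most $K^b$ per
block. This choice does not depend on $p$ or on the numbers $s_j$. Then set $p=340b$.

\begin{proof}[Proof of Theorem \ref{thm:solve}]
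Apply Lemma \ref{lem:step} recursively. Since $\ell_0\ge p\ge16b$, we have
$\ell_{j+1}\ge(1+\frac1{16b})\ell_j$. Hence
$\sum_j1/D_j\le Cs_0^{-1/p}\le C\eps$, and the total loss is a factor $1+C\eps$.

At level $0$ there is one problem. It has at most $CN$ blocks, each with at most
$\eps^{-C}$ rows and columns, so the additional work there is $\eps^{-C}N$.

Now let $1\le j<L$, so that $s_j<N$. By Lemma \ref{lem:tree}(3), a problem of level
$j$ has at most $CN/s_j$ blocks, and each block is made from at most $Cs_{j+1}/s_j$
matrices. We may therefore take
\[
K=C\,\frac{s_{j+1}}{s_j}\,D_{j+1}\le Cs_j^{1/(8b)+2/p},
\qquad\text{so that}\qquad K^b\le Cs_j^{1/4}.
\]
As $\eps$ is small, $144D_i^4\le s_i^{5/p}$ for all $i$. Moreover
$\ell_1+\dots+\ell_j\le17b\,\ell_j$. So the number of problems of level $j$ that are
ever solved is
\[
\prod_{i=1}^j144D_i^4\le s_j^{85b/p}=s_j^{1/4}.
\]
The additional work for all of them together is at most
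\[
s_j^{1/4}\cdot\frac{CN}{s_j}\cdot Cs_j^{1/4}\le CNs_j^{-1/2}.
\]
The sum over $j$ is at most $CN$. The storage is bounded by the work.
\end{proof}

\section{Query work}\label{sec:query}

\subsection{Evaluating on a list}

To compute $J_x\Fr$, descend from the root. At each node enter $v'$ if $x\in U'$,
and enter $v''$ if $x\in U''$. By Lemma \ref{lem:cut}(3), a child that is not entered
does not affect the jet. An internal node costs $C$ work, and a leaf costs
$\eps^{-C}$.

A point of $E$ reaches $v$ only if it belongs to $E_v$, and a point of $Y$ only if it
belongs to $Y_v$. By parts 1 and 2 of Lemma \ref{lem:tree}, the jets of $\Fr$ at all
points of $E$ and $Y$ are computed, one point at a time, with total work
\begin{equation}\label{eq:batch}
(N+\#Y)(C\log N+\eps^{-C}).
\end{equation}

\subsection{Evaluating the interpolant}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For part 1, build the tree with $Y$ empty. Theorem \ref{thm:solve} and Proposition
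\ref{prop:reduce} give an assignment of cost $\mu\le(1+C\eps)\|f\|_E$. Output
$M=(1+C\eps)\mu$, with the constant from Proposition \ref{prop:reduce}, and the jets
of $\Fr$ on $E$. Then $\|f\|_E\le\|\Fr\|\le M$. The work is bounded by Lemma
\ref{lem:tree}(4), Theorem \ref{thm:solve} and \eqref{eq:batch}.

For part 2, first apply Proposition \ref{prop:sample} to $Z=E$, without forming the
matrix $A$. This gives an operator $R$ and a list $Y$ of at most $\eps^{-C}N$ points.
Build the tree with this list, find $\Fr$ as before, and compute the sample
$w=w(\Fr)$. The work so far is $\eps^{-C}N\log N$. By Proposition \ref{prop:sample},
$Rw$ is an interpolant of norm at most $(1+C\eps)\|f\|_E$, with query work
$C\log N+\eps^{-C}$.

To reduce the query work further, fix a bump $\psi$ supported in $[-1,1]^d$ whose
integer translates sum to one. Let $F$ be obtained from $Rw$ by replacing each
$\Psi_Q$ with
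\[
\widetilde\Psi_Q(x)=\sum_{y\in Y_Q}\psi\Big(\frac{x-y}\sigma\Big)\,J_y\Psi_Q(x).
\]
By \eqref{eq:GQ}, the bound \eqref{eq:Psi} holds with an extra factor $\|\Fr\|$. So
Taylor's theorem gives, on $2Q$ and for $|\alpha|\le m$,
\[
|\partial^\alpha(\widetilde\Psi_Q-\Psi_Q)|\le
C\sigma^{m+1-|\alpha|}r^mh^{-m-1}\|\Fr\|\le C\eps r^{m-|\alpha|}\|\Fr\|.
\]
Hence $\|F-Rw\|\le C\eps\|\Fr\|$. Also $F=Rw$ near $E$, so $F$ is an interpolant.

We compute the polynomials $J_y\Psi_Q$ in advance and keep them in a sorted table of
length $\eps^{-C}N$. A query then needs $C$ calls to the procedures of Theorem
\ref{thm:geom}, $C$ searches in tables of that length, and $C$ other operations. This
is $C\log(N/\eps)$ work.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Take $m=2$ and the operator norm of the Hessian, with all $k_a=1$ or all $k_a=0$. Parts
1 and 3 of Proposition \ref{prop:sample} turn any $C^{1,1}$ interpolant into a $C^2$
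interpolant, with an arbitrarily small loss in $\Lip(\nabla F)$. So $\|f\|_E$ is also
the infimum over $C^{1,1}(\R^d)$, and Theorem \ref{thm:main} applies.
\end{proof}

\section{A lower bound}\label{sec:lower}

In this section $\|F\|=\Lip(\nabla F)$ and $k_a\le1$.

\begin{remark}
Here $M$ can be computed with arithmetic and comparisons only, which is the model of
\cite{HHM}. For affine polynomials $(P_a)_{a\in Z}$, Le Gruyer
\cite[Theorem 1.1 and Proposition 2.2]{LG} shows that the least value of
$\Lip(\nabla F)$ among extensions is
\[
\max_{a\ne a'}\Big(\sqrt{A_{aa'}^2+|B_{aa'}|^2}+|A_{aa'}|\Big),
\]
where
\[
A_{aa'}=\frac{(P_a-P_{a'})(a)+(P_a-P_{a'})(a')}{|a-a'|^2},\qquad
B_{aa'}=\frac{\nabla P_a-\nabla P_{a'}}{|a-a'|}.
\]
Each term is a fixed norm of $(A_{aa'},B_{aa'})\in\R^{d+1}$. Approximate this norm as
in \eqref{eq:Xi}, and approximate $|a-a'|$ by bisection. This gives leaf matrices $A_v$
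without any use of dyadic cubes. The proofs of Lemma \ref{lem:cut}(4) and Proposition
\ref{prop:reduce} apply to $C^{1,1}$ functions, with second derivatives taken almost
everywhere. Sections \ref{sec:tree} and \ref{sec:solve} round only parameters such as
$\delta_v$ and $D_j$, and these can be found by binary search.
\end{remark}

In this model a standard argument shows that the dependence on $N$ is optimal.

\begin{proposition}
Fix $\Theta\ge1$ and let $N$ be odd. An algebraic computation tree that computes, from
any $N$ function values, a number $M$ with $\|f\|_E\le M\le\Theta\|f\|_E$ has depth
$\Omega(N\log N)$.
\end{proposition}

\begin{proof}
Let $N=2n+1$. On a coordinate axis, prescribe the value $0$ at $0,1,\dots,n$ and the
value $1$ at $x_1,\dots,x_n$. Let $W\subset\R^n$ be the set of $x$ for which the tree
outputs a number $M\le2\pi^2\Theta$. Every permutation of
$(\frac12,\frac32,\dots,n-\frac12)$ lies in $W$, as the interpolant
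$\sin^2(\pi\,\cdot)$ shows.

Consider a path between two different permutations. Some $x_i$ must reach an integer,
and until this first happens the $N$ points are distinct. If $x_i$ has fractional part
$s$, a second divided difference gives $\|f\|_E\ge2/(s(1-s))$. So the path leaves $W$,
and $W$ has at least $n!$ connected components. By Ben-Or's theorem \cite{BO}, a tree
that decides membership in a subset of $\R^n$ with $k$ components has depth at least
$c\log k-Cn$.
\end{proof}

\section{Conclusion}

For every order of smoothness and every dimension, an interpolant within a factor
$1+\eps$ of minimal can be computed with the same order of work in $N$ as one within a
large constant factor. The price is polynomial in $1/\eps$. The proof needs no closed
formula for the optimal norm. It uses that two interpolants which agree on a small grid
can be patched almost without loss, and that a tree of such constraints can be solved
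with linear work.

The result is theoretical. The exponent of $1/\eps$ is large and grows with $m$ and
$d$, and the algorithm has not been implemented. For jets in $C^{1,1}(\R^d)$, the
algorithm of \cite{HHM} keeps the advantage of producing an exactly minimal
interpolant. We do not know the best exponent of $1/\eps$, or whether a power of
$\log(1/\eps)$ is compatible with nearly linear work in $N$.

\appendix
\section{Convex optimization}\label{app}

The methods below are standard. We give proofs because we need bounds that do not
depend on the conditioning of the matrices.

\begin{lemma}\label{lem:reg}
Let an affine subspace of $\R^K$ be given by a parametrization with at most $K$
parameters, where $K\ge2$, and let $0<\eta\le1$. With $(K/\eta)^{O(1)}$ work one can
find a point of it, and parameters for that point, whose $\ell^\infty$ norm is at most
$1+\eta$ times the minimum.
\end{lemma}

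\begin{proof}
Let $y^*$ be a minimizer and $\mu=\|y^*\|_\infty$. Start from the point $y^0$ of least
Euclidean norm, and put $\mu_0=\|y^0\|_\infty$. We may assume $\mu_0>0$. Then
$\mu\le\mu_0\le\sqrt K\mu$ and $|y^0-y^*|\le|y^*|\le\sqrt K\mu_0$. Let
$\beta=\eta\mu_0/K\le\eta\mu$, and let $\Pi$ be the orthogonal projection onto the
direction of the subspace.

At the current point $y$, choose a signed coordinate vector $e$ with
$\langle e,y\rangle=\|y\|_\infty$, and move to $y-\beta\Pi e$. If
$\|y\|_\infty>\mu+\beta$, then $\langle\Pi e,y-y^*\rangle>\beta$, so $|y-y^*|^2$
decreases by more than $\beta^2$. Hence the best point seen in
$\lceil K^3/\eta^2\rceil$ steps is as required. Its parameters are found by Gaussian
elimination.
\end{proof}

\begin{lemma}\label{lem:quot}
Let $H$ be a matrix with at most $K$ rows and columns, where $K\ge2$, acting on pairs
$(u,z)$. Let $q(u)=\min_z\|H(u,z)\|_\infty$ and $1/K\le\eta\le1$. Each of the following
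takes $K^{O(1)}$ work.
\begin{enumerate}
\item Given $u$, find $z$ with $\|H(u,z)\|_\infty\le(1+\eta)q(u)$.
\item Given a nonzero linear functional $\xi$ that vanishes on $\{q=0\}$, find $g$ with
$q(g)\le1$ and $|\xi(u)|\le(1+\eta)\xi(g)q(u)$ for all $u$.
\item Find a linear surjection $\pi$ onto a coordinate space such that
$\|\pi u\|_\infty\le q(u)\le4\|\pi u\|_1$ for all $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 is Lemma \ref{lem:reg}. For part 2, let $\mu^*>0$ be the minimum of
$\|H(u,z)\|_\infty$ subject to $\xi(u)=1$, so that $|\xi|\le q/\mu^*$. Lemma
\ref{lem:reg} gives a feasible pair $(u,z)$ of value $\mu\le(1+\eta)\mu^*$. Take
$g=u/\mu$.

Part 3 is the barycentric spanner construction of \cite{AK}. By linear algebra, pass to
the quotient by $\{q=0\}$; if it is trivial, take $\pi=0$. On the quotient,
$q_2(u)=\min_z|H(u,z)|$ is a Euclidean norm with a computable quadratic form, and
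$q_2\le\sqrt Kq$. Choose a $q_2$-orthogonal basis $g_1,\dots,g_k$. Scale each $g_i$ so
that the least squares vector $H(g_i,z)$ has $\ell^\infty$ norm one. Then
$q(g_i)\le1\le q_2(g_i)$.

Let $\xi_1,\dots,\xi_k$ be the dual basis, and apply part 2 to each $\xi_i$. If some
answer $g$ has $\xi_i(g)>2$, replace $g_i$ by $g$, recompute the dual basis, and repeat.
Each replacement more than doubles the $q_2$-volume spanned by the basis. This volume
starts at $1$ or more, and never exceeds $K^{k/2}$ by Hadamard's inequality. So the
process stops after at most $K\log_2K$ replacements. At that point $|\xi_i|\le4q$ for
all $i$, and $q\le\sum_i|\xi_i|$ because $q(g_i)\le1$. Take
$\pi=\frac14(\xi_1,\dots,\xi_k)$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Arora} S. Arora, Polynomial time approximation schemes for Euclidean traveling
salesman and other geometric problems, \emph{J. ACM} 45 (1998), 753--782.

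\bibitem{AM} S. Arya and D. M. Mount, Approximate range searching, \emph{Comput. Geom.}
17 (2000), 135--152.

\bibitem{AMNSW} S. Arya, D. M. Mount, N. S. Netanyahu, R. Silverman and A. Y. Wu, An
optimal algorithm for approximate nearest neighbor searching in fixed dimensions,
\emph{J. ACM} 45 (1998), 891--923.

\bibitem{AK} B. Awerbuch and R. Kleinberg, Online linear optimization and adaptive
routing, \emph{J. Comput. System Sci.} 74 (2008), 97--114.

\bibitem{ALM} D. Azagra, E. Le Gruyer and C. Mudarra, Explicit formulas for $C^{1,1}$
and $C^{1,\omega}_{\mathrm{conv}}$ extensions of $1$-jets in Hilbert and superreflexive
spaces, \emph{J. Funct. Anal.} 274 (2018), 3003--3032.

\bibitem{BO} M. Ben-Or, Lower bounds for algebraic computation trees, \emph{Proc. 15th
ACM STOC} (1983), 80--86.

\bibitem{Bl} D. Blackwell, An analog of the minimax theorem for vector payoffs,
\emph{Pacific J. Math.} 6 (1956), 1--8.

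\bibitem{BFPRT} M. Blum, R. W. Floyd, V. Pratt, R. L. Rivest and R. E. Tarjan, Time
bounds for selection, \emph{J. Comput. System Sci.} 7 (1973), 448--461.

\bibitem{CK} P. B. Callahan and S. R. Kosaraju, A decomposition of multidimensional
point sets with applications to $k$-nearest-neighbors and $n$-body potential fields,
\emph{J. ACM} 42 (1995), 67--90.

\bibitem{DLY} S. Dong, Y. T. Lee and G. Ye, A nearly-linear time algorithm for linear
programs with small treewidth: a multiscale representation of robust central path,
arXiv:2011.05365.

\bibitem{F1} C. Fefferman, The $C^m$ norm of a function with prescribed jets I,
\emph{Rev. Mat. Iberoam.} 26 (2010), 1075--1098.

\bibitem{F2} C. Fefferman, The $C^m$ norm of a function with prescribed jets II,
\emph{Rev. Mat. Iberoam.} 25 (2009), 275--421.

\bibitem{FLP} C. Fefferman, Interpolation by linear programming I, \emph{Discrete
Contin. Dyn. Syst.} 30 (2011), 477--492.

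\bibitem{F3} C. Fefferman, Nearly optimal interpolation of data in $C^2(\R^2)$. Part I,
\emph{Rev. Mat. Iberoam.} 28 (2012), 415--533.

\bibitem{FK1} C. Fefferman and B. Klartag, Fitting a $C^m$-smooth function to data I,
\emph{Ann. of Math.} 169 (2009), 315--346.

\bibitem{FK2} C. Fefferman and B. Klartag, Fitting a $C^m$-smooth function to data II,
\emph{Rev. Mat. Iberoam.} 25 (2009), 49--273.

\bibitem{GHMNX} A. Gustafson, M. Hirn, K. Mohammed, H. Narayanan and J. Xu, Structural
risk minimization for $C^{1,1}(\R^d)$ regression, arXiv:1803.10884.

\bibitem{HM} S. Har-Peled and M. Mendel, Fast construction of nets in low-dimensional
metrics and their applications, \emph{SIAM J. Comput.} 35 (2006), 1148--1184.

\bibitem{HHM} A. Herbert-Voss, M. J. Hirn and F. McCollum, Computing minimal
interpolants in $C^{1,1}(\R^d)$, \emph{Rev. Mat. Iberoam.} 33 (2017), 29--66;
arXiv:1411.5668.

\bibitem{KZ} A. Kratsios and P. Zimmermann, A computationally-efficient closed-form
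$C^{s,1}$-extension formula, arXiv:2610.12239.

\bibitem{LG} E. Le Gruyer, Minimal Lipschitz extensions to differentiable functions
defined on a Hilbert space, \emph{Geom. Funct. Anal.} 19 (2009), 1101--1118.

\bibitem{Peng} R. Peng, Approximate undirected maximum flows in
$O(m\,\mathrm{polylog}(n))$ time, \emph{Proc. 27th ACM--SIAM SODA} (2016), 1862--1867.

\bibitem{Wells} J. C. Wells, Differentiable functions on Banach spaces with Lipschitz
derivatives, \emph{J. Differential Geom.} 8 (1973), 135--152.

\end{thebibliography}

\end{document}
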